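\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{exam}{Example}
\newtheorem{coro}{Corollary}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}

\title{Stationary Markov Perfect Equilibria with Deterministic State Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The general existence theorems for stationary Markov perfect equilibria require a noisy law of motion. They exclude games in which a continuous choice made today is the state tomorrow. We prove existence for such games. If one player moves in each period, a pure equilibrium exists as soon as the mover's marginal payoffs are subject to a transitory shock with a density, however small. Payoffs must be smooth but need not be concave or supermodular. The dimension of the state, the number of players and the (summable) discount functions are arbitrary. For two alternating players, and for a quasi-hyperbolic decision maker, an equilibrium exists with no shock at all. With simultaneous moves, a small infinite-dimensional payoff shock suffices, while shocks to marginal payoffs do not. The main tool is that the distribution of an optimal choice is continuous in the state in total variation, uniformly over all continuation values.

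\medskip
\noindent\textbf{Keywords}: Stochastic game, stationary Markov perfect equilibrium, deterministic transitions, payoff shocks, asynchronous moves, time inconsistency.
\end{abstract}

\tableofcontents

\section{Introduction}

In many dynamic games the state is whatever was chosen in the previous period. A firm faces the price to which its rival is committed, a government inherits a policy, and a consumer starts with the assets that she saved. The usual solution concept for such games is stationary Markov perfect equilibrium, in which behavior depends on the current state alone.

Such equilibria exist when there are finitely many states \cite{Shapley,Fink}. For general state spaces, \cite{NR} and \cite{DGMM} obtained them with a public randomization device, and \cite{Duggan} replaced the device by payoff-relevant noise. He and Sun \cite{HS} unified these results under the condition of a decomposable coarser transition kernel. Some condition is needed, by the example in \cite{LM}.

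All these theorems assume that the distribution of the next state is continuous in the actions in the total variation norm, or make a closely related assumption, and that it has a density with respect to a fixed measure. This fails completely when a continuous action becomes the state, since distinct actions then lead to mutually singular distributions. Applications are therefore modified to fit the theory. Prices lie on a finite grid in the duopoly models of \cite{MT} and \cite{HS}. The chosen policy or investment is randomly perturbed before it becomes the state in \cite{DK} and \cite{BR89}. Without such changes, existence is known mainly for one-dimensional models with monotone policies \cite{Leininger,BR87,Sundaram,BRW}.

This paper gives existence theorems that leave the deterministic transition as it is.

\begin{enumerate}
\item Suppose that one player moves in each period and that her marginal payoffs are subject to a transitory shock, such as a cost or taste shock. Theorem~\ref{thm-main} shows that there is a stationary Markov perfect equilibrium in pure strategies. The shock may be arbitrarily small and has no effect on the law of motion.
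\item Theorem~\ref{thm-nonoise} shows that no shock is needed if two players alternate, or if the movers are the successive selves of a quasi-hyperbolic agent. Compactness and continuity are enough.
\item Theorem~\ref{thm-sim} treats simultaneous moves. One infinite-dimensional payoff shock, which can be made arbitrarily small, gives existence in all smooth games.
\end{enumerate}

Proposition~\ref{prop-counter} shows that the three cases really differ. Existence can fail with three players and no shock, and it can fail with simultaneous moves and shocks to marginal payoffs only.

The difficulty behind Theorem~\ref{thm-main} is the following. A payoff shock makes the optimal choice almost surely unique, so continuous continuation values generate continuous current values. A fixed-point argument needs more, namely a modulus of continuity that is preserved from one period to the next. The envelope theorem gives one for the mover. It gives none for the other players, whose continuation values are evaluated at the mover's choice, so that their irregularities can apparently be amplified without limit.

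We show that this amplification does not occur. For most values of the shock, a small change in the state can be offset by a small change in the shock so that the optimal action stays \emph{exactly} the same. The estimates do not depend on the continuation value. Thus optimal behavior supplies the norm continuity that the law of motion lacks, and Schauder's theorem applies.

Section~\ref{sec-model} describes the model and Section~\ref{sec-results} states the main results. Section~\ref{sec-app} contains applications and Section~\ref{sec-ext} the extension to simultaneous moves. Section~\ref{sec-disc} discusses earlier work, finite grids and the minimality of the assumptions. Section~\ref{sec-conc} concludes. The longer proofs are in the Appendix.

\section{Stochastic Games with a Deterministic State}\label{sec-model}

A state is a triple $s=(k,z,r)$. Here $k$ is the action chosen in the previous period, $z$ is a component with a noisy law of motion as in \cite{HS}, and $r$ is a transitory shock. Formally, the game consists of the following.

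\begin{itemize}
\item $I=\{1,\dots,m\}$ is the set of players.
\item $K$ and $R$ are nonempty compact subsets of $\bR^d$, and $Z$ is a measurable space with a countably generated $\sigma$-algebra. The state space is $K\times Z\times R$.
\item At $(k,z,r)$, player $\iota(z)$ chooses an action $x\in A(z)\subseteq K$. The map $\iota$ is measurable, and $A$ is a measurable correspondence with nonempty compact values.
\item Player $i$ receives $u_i(k,x,z,r)\in[-C,C]$. This function is measurable in $z$ and continuous in $(k,x,r)$. We write $u=(u_1,\dots,u_m)$.
\item The next state $(k',z',r')$ is determined as follows.
\begin{enumerate}
\item $k'=x$.
\item $z'$ has a jointly measurable density $q(z'|z,x)$ with respect to a fixed probability measure $\lambda$. For each $z$, the map $x\mapsto q(\cdot|z,x)$ is continuous in $L_1(\lambda)$.
\item Given $z'$, the shock $r'$ has a jointly measurable Lebesgue density $\psi(r'|z')$, which vanishes outside $R$.
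\end{enumerate}
\item Player $i$ gives weight $\delta_i(t)\ge0$ to the payoff $t$ periods ahead, where $\delta_i(0)=1$ and $\sum_t\delta_i(t)<\infty$.
\end{itemize}

The order of moves may be random, and actions may influence it. A production function $g$ is accommodated by letting payoffs depend on $k$ through $g(k,z)$.

A stationary Markov strategy profile is a measurable map $f$ that assigns to each state $(k,z,r)$ a probability measure on $A(z)$. It is \emph{pure} if these measures are point masses. It is a \textbf{stationary Markov perfect equilibrium} if, at every state $s=(k,z,r)$ and with $i=\iota(z)$, the measure $f(s)$ is concentrated on the maximizers over $x\in A(z)$ of
\begin{equation}\label{eq-eq}
u_i(k,x,z,r)+\sum_{t\ge1}\delta_i(t)\,\bE^f\big[u_i(k_t,x_t,z_t,r_t)\,\big|\,s_0=s,\ x_0=x\big].
\end{equation}
If $\delta_i(t)=\beta_i^t$, this is equivalent to optimality against all history-dependent deviations \cite{Blackwell}. For other discount functions it is the notion of consistent planning in \cite{Strotz}.

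\section{Main Results}\label{sec-results}

\subsection{Shocks to marginal payoffs}

\begin{defn}\label{defn-shock}
The game has \textbf{marginal payoff shocks} if, for each $z$, the mover's payoff has the form
$$u_{\iota(z)}(k,x,z,r)=F(k,x)+r\cdot\xi(k,x)+c(k,r),$$
where $F\colon K\times U\to\bR$ and $\xi\colon K\times U\to\bR^d$ for some open set $U\supseteq K$, and
\begin{enumerate}
\item $F$, $\xi$ and their first and second derivatives in $x$ are continuous in $(k,x)$;
\item for each $k$, the map $\xi(k,\cdot)$ is one-to-one on $K$, and $D_x\xi(k,x)$ is invertible for all $x\in K$.
\end{enumerate}
The objects $F$, $\xi$, $c$ and $U$ may depend on $z$, with no uniformity in $z$.
\end{defn}

The leading case is $\xi(k,x)=x$, in which $r$ shifts the marginal payoff of each coordinate of the action.

\begin{exam}\label{ex-1}
Let $K=[0,1]$, and let the mover's payoff be $-(x-k)^4+rx$ with $r$ uniform on $[-\eta,\eta]$. This game has marginal payoff shocks. The coefficient of $x^3$ reveals $k$, so the random payoff functions faced after two different actions have mutually singular distributions. Hence one cannot restore norm continuity by relabeling the states.
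\end{exam}

\begin{thm}\label{thm-main}
Every game with marginal payoff shocks has a stationary Markov perfect equilibrium in pure strategies. In this equilibrium, for every $(k,z)$, the prescribed action is the unique best reply for almost every $r$. The players' expected payoffs before $r$ is drawn are continuous in $k$.
\end{thm}

The theorem rests on a fact about static optimization. Fix $F$ and $\xi$ as in Definition~\ref{defn-shock}, and a density $\psi$ on $R$. A \emph{menu} is a pair $(A,\varphi)$, where $A\subseteq K$ is nonempty and compact and $\varphi\colon A\to\bR$ is continuous. Given a menu, let $x(k,r)$ be a maximizer of
\begin{equation}\label{eq-static}
F(k,x)+r\cdot\xi(k,x)+\varphi(x),\qquad x\in A.
\end{equation}

\begin{lem}\label{lem-key}
For every menu and every $k$, the maximizer of \eqref{eq-static} is unique for almost every $r\in\bR^d$. Moreover, for every $k\in K$ and $\eta>0$ there is a neighborhood of $k$, \textbf{independent of the menu}, with the following property. For each $\tilde k$ in it and each menu, there are random vectors $r$ and $\tilde r$, both with density $\psi$, such that
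$$\Pr\big(x(k,r)=x(\tilde k,\tilde r)\ \text{ and }\ |r-\tilde r|\le\eta\big)\ge1-\eta.$$
\end{lem}

In the game, $\varphi$ is the mover's continuation value. What matters is that the neighborhood does not depend on its modulus of continuity.

\subsection{Games without shocks}

We now remove $z$ and $r$ altogether. Let $K$ be any compact metric space. At state $k_t$ the mover chooses $k_{t+1}\in A(k_t)$, where $A$ is locally constant and its values are nonempty, open and closed in $K$. For instance, $A(k)=K$, or $K$ is the disjoint union of the action spaces of two alternating players.

\begin{defn}\label{defn-two}
Such a game has \textbf{two-step preferences} if, along every play, the payoffs $U_t$ of the successive movers are the bounded solution of
$$U_t=u(k_t,k_{t+1})+h(k_{t+1},k_{t+2})+\gamma(k_{t+1})U_{t+1}+\alpha(k_{t+1})U_{t+2},$$
where $u,h,\gamma,\alpha$ are continuous real functions and $\max_k(|\gamma(k)|+|\alpha(k)|)<1$.
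\end{defn}

Three standard models have this form.
\begin{itemize}
\item \emph{Two alternating players.} Let $K$ be the disjoint union of action spaces $X_1$ and $X_2$. When the mover is $i$, take $u=u_i$, $h=\beta_iu_i$, $\gamma=0$ and $\alpha=\beta_i^2$.
\item \emph{Quasi-hyperbolic discounting} \cite{PP}, with weights $1,\beta\delta,\beta\delta^2,\dots$. Take $h=-\delta(1-\beta)u$, $\gamma=\delta$ and $\alpha=0$.
\item \emph{Altruistic generations} with additive utility. Here $h$ is the concern for the child's consumption and $\gamma$ is the weight on the child's welfare.
\end{itemize}

As before, a stationary Markov perfect equilibrium is a Borel rule $k\mapsto\sigma(\cdot|k)$ that is optimal for the mover at every state, given that all later movers follow it.

\begin{thm}\label{thm-nonoise}
Every game with two-step preferences has a stationary Markov perfect equilibrium, in which the mover randomizes between at most two actions at each state.
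\end{thm}

\section{Applications}\label{sec-app}

\subsection{Dynamic duopoly with a continuum of actions}

As in \cite{MT}, two firms take turns in choosing an action, to which they are then committed for two periods. An action may be a vector of prices, quantities or product characteristics. If the action spaces are compact and the profits are continuous, Theorem~\ref{thm-nonoise} gives a stationary Markov perfect equilibrium. No grid, symmetry or complementarity is required.

Suppose in addition that the mover sets $d$ prices $x$ and earns $(x-c-r)\cdot D(k,x)$ in the current period, where $k$ is the rival's price vector and $r$ is a cost shock. If the demand system $D$ is twice continuously differentiable, and is one-to-one in $x$ with a nonsingular Jacobian, then Definition~\ref{defn-shock} holds with $\xi=-D$. Theorem~\ref{thm-main} then gives a pure equilibrium.

\subsection{Policy choice with political turnover}

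There are $m$ parties. The party in power replaces the inherited policy $k\in\bR^d$ by a policy $x$ and receives $-|x-b_i-r|^2-\kappa(k,x)$. Here $b_i+r$ is its current ideal point and $\kappa$ is a smooth adjustment cost. The other parties have arbitrary continuous payoffs. The probability that each party wins the next election depends continuously on $x$. Theorem~\ref{thm-main} applies with $\xi(k,x)=2x$, for any number of parties and policy dimensions.

\subsection{Resource extraction and growth}

Budget constraints that depend on $k$ can be handled when utility is unbounded below. Let $K=[0,\bar g]^d$, and let the stocks available after $k$ has been left be $g(k)\in[\underline g,\bar g]^d$. We assume only that $g$ is continuous and $\underline g>0$. The mover leaves $x\in K$ and consumes $g(k)-x$, which must be strictly positive.

\begin{coro}\label{coro-growth}
\begin{enumerate}
\item Suppose that $m$ players with discount factors $\beta_i<1$ take turns in harvesting. The mover $i$ receives $\sum_lr_lU_{il}(g_l(k)-x_l)$, and the others receive $0$. Each $U_{il}$ is $C^2$ on $(0,\infty)$ with $U_{il}'>0$ and $U_{il}(0+)=-\infty$. The shocks $r$ are i.i.d.\ with a density on a compact set $R\subseteq(0,\infty)^d$. Then there is a pure stationary Markov perfect equilibrium.
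\item Suppose that a quasi-hyperbolic agent, with $0<\beta\le1$ and $0<\delta<1$, has a continuous utility $U$ on $(0,\bar g]^d$, and that $U(c)\to-\infty$ as $\min_lc_l\to0$. Then there is a stationary Markov perfect equilibrium, without any shock.
\end{enumerate}
\end{coro}

\begin{proof}
(1) Fix $c_0\in(0,\underline g)$. Replace each $U_{il}$ by a $C^2$ function on $\bR$ that has a positive derivative and agrees with $U_{il}$ on $[c_0,\infty)$, and allow every $x\in K$. Theorem~\ref{thm-main} gives a pure equilibrium of this game. There is a constant $B$, independent of $c_0$, such that all stage payoffs are at most $B$ and the action $x=0$ yields at least $-B$. So player $i$'s equilibrium continuation values are bounded in absolute value by $B/(1-\beta_i)$. If $c_0$ is small, any action that makes some coordinate of consumption less than $c_0$ is strictly worse than $x=0$, under either utility function. The equilibrium is therefore feasible and optimal in the original game.

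(2) Let $u(k,x)=\max\{U(g(k)-x),-L\}$ if $x$ is feasible, and $u(k,x)=-L$ otherwise. This function is continuous, so Theorem~\ref{thm-nonoise} gives an equilibrium $\sigma$ when every $x\in K$ is allowed. Choose $B>0$, independent of $L$, with $u\le B$ and $u(k,0)\ge-B$. Let $V(k)$ be the mover's payoff at $k$. Her continuation payoff after choosing $x$ is
$$W(x)=\delta V(x)-\delta(1-\beta)\int u(x,x')\,\sigma(dx'|x),$$
and $\delta\inf V-B\le W\le B/(1-\delta)$. Since $V\ge-B+W(0)$, we get $\inf V\ge-2B/(1-\delta)$. Every action that is used thus has $u=V-W\ge-3B/(1-\delta)$. For large $L$ these actions are feasible and their payoffs are not truncated. Truncation only raises the payoffs of deviations, so $\sigma$ is an equilibrium of the original model.
\end{proof}

\section{An Extension to Simultaneous Moves}\label{sec-ext}

Now let $K=\prod_iK_i\subseteq\bR^d$, and let all players choose $x_i\in A_i(z)\subseteq K_i$ simultaneously. As before, each $A_i$ is measurable with nonempty compact values, $k'=x$, and $z$ moves as in Section~\ref{sec-model}. Discounting is geometric, and equilibrium is defined as in \cite{HS}. Call the game \emph{smooth} if the payoffs $u_i(k,x,z)$ are defined for $x$ in a fixed open set containing $K$, and if they and their derivatives in $x$ up to order $d+1$ are bounded, measurable in $z$ and continuous in $(k,x)$.

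Rescale so that $K\subseteq(0,1)^d$. Let $(e_n)_{n\in\mathbb Z^d}$ be the real trigonometric orthonormal basis on the unit cube, and put $c_n=(1+|n|)^{-d-1}$. Fix a continuous function $e_*$ on $K$ and a number $\eta>0$. In each period, add to player $i$'s payoff the shock
\begin{equation}\label{eq-shock}
\eta\Big(\zeta_*e_*(x)+\sum_nc_n\zeta_{i,n}e_n(x)\Big).
\end{equation}
The variables $\zeta_*$ and $\zeta_{i,n}$ are drawn afresh and independently, with density $\cos^2(\pi t/2)$ on $[-1,1]$, and they are part of the current state. The shock is bounded by a constant multiple of $\eta$, and its distribution does not depend on the payoffs.

\begin{thm}\label{thm-sim}
For every $\eta>0$, every smooth game with the payoff shock \eqref{eq-shock} has a stationary Markov perfect equilibrium.
\end{thm}

This result is easier than Theorem~\ref{thm-main}. The shock is now rich enough to hide a small change in $k$, so the relabeling that fails in Example~\ref{ex-1} succeeds, and Theorem~1 of \cite{HS} applies.

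\section{Discussion}\label{sec-disc}

\paragraph{Noisy transitions}\

The shock $r$ is a noise component in the sense of \cite{Duggan}. In \cite{Duggan} and \cite{HS}, such a component serves to convexify equilibrium payoffs, and compactness comes from the assumptions on the law of motion. In Theorem~\ref{thm-main} the shock provides compactness as well. The closest model is that of \cite{DK}, which has both preference shocks and a noisy status quo. It also includes voting, which we do not cover. For quasi-hyperbolic decision processes with dominated, norm-continuous transitions, equilibria that randomize between two actions were obtained in \cite{JN}.

\paragraph{Deterministic transitions}\

History-dependent equilibria of continuous games exist under perfect information \cite{Harris} or with public randomization \cite{HRR}. Approximate equilibria under weak continuity are studied in \cite{SAY}. Exact stationary equilibria are obtained in \cite{HL} for purely atomic transitions with a smooth orbit relation, and in \cite{AD} for bargaining games with patient players. The results of \cite{Leininger,BR87,Sundaram,BRW} use a one-dimensional state and monotone policies, and they yield pure equilibria without shocks. Theorem~\ref{thm-nonoise} needs no order structure but allows randomization. Its proof resolves ties in a limit of finite games, an idea related to \cite{Harris} and \cite{SZ}.

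\paragraph{Perturbed optimization}\

Lemma~\ref{lem-key} combines two known devices. The first is the maximal function bound on the second-order behavior of a convex function, which is a quantitative form of Alexandrov's theorem. The second is to shift a random linear term so that the optimizer is unchanged. It is used in the analysis of ``objective perturbation'' in differential privacy, for strongly convex problems in \cite{CMS} and for discrete domains in \cite{NRVW}. Here neither curvature nor a separation between alternatives is available, and the estimate must be uniform over all menus.

\paragraph{Finite grids}\

Equilibria are usually computed after restricting actions to a grid. The uniformity in Lemma~\ref{lem-key} justifies this practice.

\begin{prop}\label{prop-grid}
Consider a game with marginal payoff shocks. Let $A^N(z)\subseteq A(z)$ be measurable correspondences with nonempty finite values that converge to $A(z)$ in the Hausdorff metric for each $z$. Let $f^N$ be any stationary Markov perfect equilibrium of the game with action sets $A^N$. Then there are a subsequence and a pure stationary Markov perfect equilibrium $f$ of the original game such that, for every $(k,z)$ and almost every $r$, the action $f^N(k,z,r)$ is pure and converges to $f(k,z,r)$.
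\end{prop}

\paragraph{Nonexistence and minimality}\

That discontinuous future behavior can leave a player without a best reply goes back to \cite{PY}. The next result uses this effect to mark the limits of our theorems.

\begin{prop}\label{prop-counter}
There are games of each of the following kinds, with polynomial payoffs, geometric discounting and finite $Z$, that have no stationary Markov perfect equilibrium, even if an i.i.d.\ sunspot is added to the state:
\begin{enumerate}
\item a three-player game as in Section~\ref{sec-model} whose payoffs do not depend on $r$;
\item a game with simultaneous moves and $k'=x$ in which each player's payoff includes a term $r_ix_i$, where the $r_i$ are public, independent and uniformly distributed.
\end{enumerate}
\end{prop}

Nor can the rule $k'=x$ be replaced by an arbitrary deterministic law of motion. The first example in \cite{Levy} has perfect information and deterministic transitions, and it has no stationary approximate equilibrium. Small payoff shocks cannot help there. Averaging the mover's equilibrium action over the shock would give a stationary approximate equilibrium of the unperturbed game.

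\section{Concluding Remarks}\label{sec-conc}

When the players choose the next state, the existence of stationary Markov perfect equilibria does not require noise in its transition. The payoff noise that suffices depends on the timing. Two alternating players need none, general asynchronous games need one shock per coordinate of the action, and simultaneous moves need a richer shock.

The results do not cover constraints that move with $k$ and bind in equilibrium, such as irreversible investment. They also do not cover continuous state variables that are carried forward unchanged while another player moves. Finding useful sufficient conditions in these cases remains open.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem-key}}

Fix $k$ and $\eta$, and let $B$ be a closed ball containing $R$. All constants below are independent of the menu. Write $J(x,r)$ for the objective \eqref{eq-static} at $k$, and let $v(r)=\max_{x\in A}J(x,r)$ for $r\in\bR^d$.

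The function $v$ is convex and $L$-Lipschitz, where $L=\max_{x\in K}|\xi(k,x)|$. If $x$ is a maximizer at $r$, then $\xi(k,x)$ is a subgradient of $v$ at $r$. Since $v$ is differentiable almost everywhere and $\xi(k,\cdot)$ is one-to-one, the maximizer is almost everywhere unique.

\medskip\noindent\emph{Step 1. At most shocks, $v$ lies below a paraboloid of fixed opening.}
Let $\mu=\Delta v$ be the distributional Laplacian of $v$, which is a nonnegative measure. Write $B(r,t)$ for the open ball and $\omega$ for the area of the unit sphere ($\omega=2$ if $d=1$). The divergence theorem, applied to mollifications of $v$, gives $\mu(B(r,t))\le\omega Lt^{d-1}$. For $N\ge\omega L$ define the closed set
$$G=\{r\in B:\ \mu(B(r,t))\le Nt^d\text{ for all }t>0\}.$$
Each $r\in B\setminus G$ is the center of a ball of radius $t<1$ whose $\mu$-measure exceeds $Nt^d$. These balls all lie in a fixed ball, whose $\mu$-measure is bounded independently of the menu. By the Vitali covering lemma, $\Leb(B\setminus G)\le C_1/N$ for a constant $C_1$. Since $\psi$ is integrable, we can fix $N>0$ so that, for every menu,
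\begin{equation}\label{eq-G}
\int_G\psi\ge1-\eta/2.
\end{equation}

Let $r\in G$ and let $p$ be a subgradient of $v$ at $r$. The function $g(h)=v(r+h)-v(r)-p\cdot h$ is convex and nonnegative, with $g(0)=0$. By the mean value formula for subharmonic functions, its average over the sphere of radius $t$ is
$$\int_0^t\frac{\mu(B(r,\tau))}{\omega\tau^{d-1}}\,d\tau\le\frac{Nt^2}{2\omega}.$$
By convexity, $g(h)$ is at most the average of $g$ over $B(h,|h|)$. Since $g\ge0$, this is at most $2^d$ times its average over $B(0,2|h|)$. With $M=2^{d+1}N/\omega$ we obtain
\begin{equation}\label{eq-parab}
v(r+h)\le v(r)+p\cdot h+M|h|^2\qquad\text{for all }h\in\bR^d.
\end{equation}

\medskip\noindent\emph{Step 2. On $G$ the maximizer is robust.}
There are constants $0<\ell\le L_1$ such that
$$\ell|x-x'|\le|\xi(k,x)-\xi(k,x')|\le L_1|x-x'|\qquad\text{for all }x,x'\in K.$$
The upper bound holds because $\xi(k,\cdot)$ is $C^1$ near the compact set $K$. If the lower bound failed, there would be convergent sequences $x_n\ne x_n'$ with difference quotients tending to $0$. Their limits would coincide by injectivity, and $D_x\xi$ would be singular at the common limit.

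Let $r\in G$, let $x$ be a maximizer at $r$, and let $x'\in A$. Put $p=\xi(k,x)$ and $p'=\xi(k,x')$. By \eqref{eq-parab},
$$J(x',r)+p'\cdot h\le v(r+h)\le J(x,r)+p\cdot h+M|h|^2.$$
Take $h=(p'-p)/(2M)$ and put $a=\ell^2/(4M)$. Then
\begin{equation}\label{eq-growth}
J(x',r)\le J(x,r)-a|x'-x|^2\qquad\text{for all }x'\in A.
\end{equation}
In particular, the maximizer $x(k,r)$ is unique on $G$. If $r,r'\in G$ have maximizers $x,x'$, then adding the two instances of \eqref{eq-growth} gives
$$2a|x-x'|^2\le(r-r')\cdot\big(\xi(k,x)-\xi(k,x')\big)\le L_1|r-r'|\,|x-x'|.$$
So $x(k,\cdot)$ is Lipschitz on $G$ with constant $L_1/(2a)$.

\medskip\noindent\emph{Step 3. A change in the shock offsets a change in the state.}
Choose $\varrho>0$ so that the closed $\varrho$-neighborhood $K^+$ of $K$ lies in $U$ and $D_x\xi$ is invertible on $K\times K^+$. For $\tilde k\in K$ and $(x,r)\in K^+\times B$, define $S(x,r)\in\bR^d$ by the linear equation
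$$\nabla_xF(\tilde k,x)+D_x\xi(\tilde k,x)^{\top}\big(r+S(x,r)\big)=\nabla_xF(k,x)+D_x\xi(k,x)^{\top}r.$$
The map $S$ does not involve the menu. It vanishes identically when $\tilde k=k$, and it and its first derivatives in $(x,r)$ are continuous in $(\tilde k,x,r)$. Hence $S\to0$ in $C^1(K^+\times B)$ as $\tilde k\to k$. Its Lipschitz constant on $K\times B$ then also tends to $0$: use the derivative bound when $|x-x'|\le\varrho$, and the bound on $|S|$ otherwise.

For $(x,r)\in K\times B$, consider the function of $x'\in K^+$ given by
$$H(x')=F(\tilde k,x')+\big(r+S(x,r)\big)\cdot\xi(\tilde k,x')-F(k,x')-r\cdot\xi(k,x').$$
By the definition of $S$, we have $\nabla H(x)=0$. Also $H\to0$ in $C^2(K^+)$ as $\tilde k\to k$, uniformly in $(x,r)$. So for all $\tilde k$ close enough to $k$,
\begin{equation}\label{eq-H}
|H(x')-H(x)|\le\tfrac a2|x'-x|^2\qquad\text{for all }x'\in K.
\end{equation}
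Here we use Taylor's formula when $|x'-x|\le\varrho$, and the bound on $|H|$ otherwise.

For $r\in G$ put $T(r)=r+S(x(k,r),r)$. The objective \eqref{eq-static} at $(\tilde k,T(r))$ is $J(\cdot,r)+H$, with $H$ defined from the pair $(x(k,r),r)$. By \eqref{eq-growth} and \eqref{eq-H}, its unique maximizer is $x(k,r)$. That is,
\begin{equation}\label{eq-same}
x(\tilde k,T(r))=x(k,r)\qquad\text{for all }r\in G.
\end{equation}
Let $\theta\in(0,1/2)$. By Step~2 and the bounds on $S$, for all $\tilde k$ in a neighborhood of $k$ that is independent of the menu, the map $r\mapsto T(r)-r$ is bounded by $\theta$ and is $\theta$-Lipschitz on $G$.

\medskip\noindent\emph{Step 4. The coupling.}
The map $T$ is one-to-one on $G$, and its inverse is Lipschitz with constant $(1-\theta)^{-1}$. Therefore, for every Borel function $\phi\ge0$,
\begin{equation}\label{eq-jac}
\int_G\phi(T(r))\,dr\le(1-\theta)^{-d}\int_{\bR^d}\phi.
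\end{equation}
Let $\nu$ be the measure on $G$ with density $(1-\theta)^d\min\{\psi(r),\psi(T(r))\}$. Then $\nu$ is at most the measure with density $\psi$. By \eqref{eq-jac}, so is its image under $T$.

For any continuous $\psi_0$ with compact support, \eqref{eq-jac} gives
$$\int_G|\psi-\psi\circ T|\le(1+2^d)\|\psi-\psi_0\|_1+\Leb(B)\sup_{|r-r'|\le\theta}|\psi_0(r)-\psi_0(r')|.$$
Choose first $\psi_0$ and then $\theta$ so that the right-hand side is at most $\eta/4$ and $(1-\theta)^d\ge1-\eta/4$. These choices do not depend on the menu. By \eqref{eq-G}, $\nu(G)\ge1-\eta$.

Take the image of $\nu$ under $r\mapsto(r,T(r))$. Each of its two marginals falls short of the law $\psi$ by a nonnegative measure of mass $1-\nu(G)$. Adding any coupling of these two remainders gives a joint law with both marginals equal to $\psi$. By \eqref{eq-same}, and since $\theta\le\eta$, it has the required property. \qed

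\subsection{Proof of Theorem~\ref{thm-main}}

Let $X$ be the Banach space of sequences $(c_t)_{t\ge0}$ in $\bR^m$ with finite norm $\sum_t2^{-t}|c_t|$. Let $\cC\subseteq X$ consist of the sequences with all $c_t\in[-C,C]^m$. This set is convex and compact, and convergence in it is coordinatewise convergence. Its elements represent streams of expected stage payoffs. Let $\cW$ be the set of continuous maps from $K$ to $\cC$, a closed convex subset of the separable Banach space $C(K,X)$.

\medskip\noindent\emph{Step 1. The one-period operator.}
For $w\in\cW$ and a state $(k,z,r)$, with $i=\iota(z)$, let $x_w(k,z,r)$ maximize
\begin{equation}\label{eq-obj}
u_i(k,x,z,r)+\sum_{t\ge0}\delta_i(t+1)\,w_{t,i}(x)
\end{equation}
over $x\in A(z)$. The sum is jointly continuous in $(w,x)$ because the weights are summable. By the measurable maximum theorem \cite[Theorem 18.19]{AB}, we may take $x_w(k,z,r)$ jointly measurable in $(w,k,z,r)$. Define
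$$\Lambda_z(w)(k)=\int_R\big(u(k,x,z,r),\,w_0(x),\,w_1(x),\dots\big)\Big|_{x=x_w(k,z,r)}\psi(r|z)\,dr\ \in\ \cC.$$

Fix $z$. Up to a term that does not depend on $x$, \eqref{eq-obj} has the form \eqref{eq-static}. Compare $\Lambda_z(w)(k)$ and $\Lambda_z(w)(\tilde k)$ by means of the coupling in Lemma~\ref{lem-key}. With probability at least $1-\eta$ the two actions coincide. On that event the entries $w_t(x)$ are equal, and the entries $u$ are close because $u(\cdot,\cdot,z,\cdot)$ is uniformly continuous. Hence the family $\{\Lambda_z(w):w\in\cW\}$ is equicontinuous at every $k$, and so uniformly equicontinuous on $K$.

Next, $\Lambda_z\colon\cW\to\cW$ is continuous. Indeed, if $w^n\to w$, then $x_{w^n}(k,z,r)\to x_w(k,z,r)$ whenever the latter is the unique maximizer, which holds for almost every $r$. Dominated convergence gives $\Lambda_z(w^n)(k)\to\Lambda_z(w)(k)$ for each $k$, and equicontinuity makes the convergence uniform. The map $(z,w)\mapsto\Lambda_z(w)$ is measurable, since its evaluation at each $k$ is.

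Let
$$\omega_z(\tau)=\sup\big\{\|\Lambda_z(w)(k)-\Lambda_z(w)(\tilde k)\|:\ w\in\cW,\ |k-\tilde k|\le\tau\big\}.$$
This function is bounded and tends to $0$ with $\tau$. It is measurable in $z$, because the supremum can be taken over a countable dense set.

\medskip\noindent\emph{Step 2. The fixed-point problem.}
Let $\cV$ be the set of $V\in L_1(\lambda;C(K,X))$ such that, for almost every $z$, the function $V(z)$ belongs to $\cW$ and has modulus of continuity at most $\omega_z$. This set is nonempty, closed and convex. For $V\in\cV$ and \emph{every} $z$, put
$$w^V_z(x)=\int_ZV(z')(x)\,q(z'|z,x)\,\lambda(dz').$$
With $C_2=\max_{c\in\cC}\|c\|$ we have
$$\|w_z^V(x)-w_z^V(\tilde x)\|\le\int_Z\omega_{z'}(|x-\tilde x|)\,q(z'|z,x)\,\lambda(dz')+C_2\|q(\cdot|z,x)-q(\cdot|z,\tilde x)\|_1.$$
The right-hand side does not involve $V$ and tends to $0$ as $\tilde x\to x$. So for each $z$ the family $\{w^V_z:V\in\cV\}$ is an equicontinuous subset of $\cW$. Define $\Phi\colon\cV\to\cV$ by $\Phi(V)(z)=\Lambda_z(w_z^V)$.

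The map $\Phi$ is continuous. If $V^n\to V$ in $L_1$, then $w_z^{V^n}(x)\to w_z^V(x)$ for all $z$ and $x$, since the $V^n$ are uniformly bounded. By equicontinuity the convergence is uniform in $x$. Thus $\Phi(V^n)(z)\to\Phi(V)(z)$ for every $z$, and hence in $L_1$.

The set $\Phi(\cV)$ is relatively compact. Let $(V^n)$ be a sequence in $\cV$ and let $D$ be a countable dense subset of $K$. As $L_1(\lambda)$ is separable, a diagonal argument gives a subsequence along which each coordinate of $z'\mapsto V^n(z')(x^\circ)$ converges weak$^*$ in $L_\infty(\lambda)$, for each $x^\circ\in D$. Fix $z$ and $x$. Then $\int V^n(z')(x^\circ)q(z'|z,x)\lambda(dz')$ converges in $\cC$. Its distance from $w_z^{V^n}(x)$ is at most $\int\omega_{z'}(|x-x^\circ|)q(z'|z,x)\lambda(dz')$, which is small when $x^\circ$ is close to $x$. Hence $w_z^{V^n}(x)$ is a Cauchy sequence. By equicontinuity,
\begin{equation}\label{eq-conv}
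w_z^{V^n}\text{ converges in }\cW\text{ for every }z.
\end{equation}
It follows that $\Phi(V^n)$ converges pointwise, and hence in $L_1$.

\medskip\noindent\emph{Step 3. The equilibrium.}
By Schauder's theorem, $\Phi$ has a fixed point $V$. Changing $V$ on a $\lambda$-null set does not affect any $w_z^V$, so we may assume that $V(z)=\Lambda_z(w_z^V)$ for every $z$. Define $f(k,z,r)=x_{w^V_z}(k,z,r)$.

By induction on $t$, the $t$-th entry of $V(z)(k)$ is the expected vector of stage payoffs under $f$, $t$ periods after $(k,z)$ and before the current shock is drawn. Consequently, the $t$-th entry of $w_z^V(x)$ is the expected vector of stage payoffs $t+1$ periods after $x$ is chosen at $z$. So \eqref{eq-obj} with $w=w_z^V$ coincides with \eqref{eq-eq}, and $f$ is an equilibrium. The best reply is almost surely unique by Lemma~\ref{lem-key}. Player $i$'s expected payoff $\sum_t\delta_i(t)V(z)(k)_{t,i}$ is continuous in $k$. \qed

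\subsection{Proof of Theorem~\ref{thm-nonoise}}

Given a Borel rule $\sigma$, the mover's expected payoff $V$ and continuation payoff $W$ satisfy
\begin{align}
V(k)&=\int\big[u(k,x)+W(x)\big]\,\sigma(dx|k),\label{eq-V}\\
W(k)&=\gamma(k)V(k)+\int\big[h(k,x)+\alpha(k)V(x)\big]\,\sigma(dx|k).\label{eq-W}
\end{align}
Substituting \eqref{eq-W} into \eqref{eq-V} gives a contraction, so the bounded solution is unique. The rule is an equilibrium if each $\sigma(\cdot|k)$ is concentrated on the maximizers of $u(k,\cdot)+W$ over $A(k)$.

Let $K_N$ be increasing finite sets with dense union, each meeting all of the finitely many sets $A(k)$. In the game restricted to $K_N$, the solution of \eqref{eq-V} and \eqref{eq-W} is continuous in $\sigma$. Kakutani's theorem therefore gives an equilibrium $(\sigma^N,V^N,W^N)$, with $V^N$ and $W^N$ bounded uniformly in $N$. Extend $V^N$ to $K$ by
$$V^N(k)=\max_{x\in A(k)\cap K_N}\big[u(k,x)+W^N(x)\big].$$
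These functions are equicontinuous, since $u$ is uniformly continuous and $A$ is locally constant. Passing to a subsequence, assume that $V^N\to V$ uniformly.

Let $E\subseteq K\times\bR$ be the set of cluster points of sequences $(k_N,W^N(k_N))$ with $k_N\in K_N$. It is compact and projects onto $K$. Define
$$W(k)=\max\{w:(k,w)\in E\}.$$
This function is upper semicontinuous. Since $A(k)$ is open, taking limits in the definition of $V^N$ gives
$$V(k)\ge u(k,x)+W(x)\qquad\text{for all }k\in K\text{ and }x\in A(k).$$
Let $M(k)$ be the set of $x\in A(k)$ at which equality holds. The correspondence $M$ has a closed graph because $W$ is upper semicontinuous.

Fix $k$. Choose a subsequence and points $k_N\in K_N$ such that $k_N\to k$, $W^N(k_N)\to W(k)$, and $\sigma^N(\cdot|k_N)$ converges weakly to some $\pi$. Every $x$ in the support of $\pi$ is a limit of points $x_N$ in the supports of $\sigma^N(\cdot|k_N)$. For these points,
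$$W^N(x_N)=V^N(k_N)-u(k_N,x_N)\longrightarrow V(k)-u(k,x).$$
Thus $W(x)\ge V(k)-u(k,x)$, and $\pi$ is concentrated on $M(k)$. In particular, $M(k)$ is nonempty.

Put $g(k,x)=\gamma(k)V(k)+h(k,x)+\alpha(k)V(x)$. This function is continuous, because it involves $V$ but not $W$. We can therefore pass to the limit in \eqref{eq-W} and obtain $W(k)=\int g(k,x)\,\pi(dx)$. Hence
$$\min_{x\in M(k)}g(k,x)\le W(k)\le\max_{x\in M(k)}g(k,x).$$
By the measurable maximum theorem there are Borel selections $x^-(k)$ and $x^+(k)$ of $M$ that attain the minimum and the maximum. Let $\sigma(\cdot|k)$ be the mixture of these two actions under which $g(k,\cdot)$ has mean $W(k)$, using $x^+(k)$ if the minimum and maximum agree. Then $\sigma$ is Borel and $(V,W)$ solves \eqref{eq-V} and \eqref{eq-W}. Each $\sigma(\cdot|k)$ is concentrated on $M(k)$, the set of maximizers. So $\sigma$ is an equilibrium. \qed

\subsection{Proof of Theorem~\ref{thm-sim}}

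We use the following special case of \cite[Theorem 1]{HS}. Consider a discounted stochastic game with a countably generated state space, compact metric action spaces, measurable action correspondences with nonempty compact values, and bounded payoffs that are measurable in the state and continuous in the actions. Suppose that the transitions are norm continuous in the actions and absolutely continuous with respect to a fixed probability measure. Suppose also that one coordinate of the next state is drawn independently of everything else from a fixed atomless distribution on an interval. Then the game has a stationary Markov perfect equilibrium.

Multiply $u_i(k,\cdot,z)$ by a fixed smooth cutoff function that equals $1$ on $K$, and regard the result as a periodic function on the unit cube. Let $\hat u_{i,n}(k,z)$ be its Fourier coefficients, and put $\theta_{i,n}(k,z)=\hat u_{i,n}(k,z)/(\eta c_n)$. By Parseval's identity, $\theta(k,z)$ is bounded in $\ell_2$ and is continuous in $k$ as an element of $\ell_2$. Since $\sum_nc_n<\infty$, the Fourier series converges uniformly. With $y=\theta(k,z)+(\zeta_{i,n})_{i,n}$, player $i$'s total stage payoff is
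$$\eta\Big(\zeta_*e_*(x)+\sum_nc_ny_{i,n}e_n(x)\Big).$$
The vector $y$ lies in a fixed countable product of compact intervals.

Consider the game with state $(z,y,\zeta_*)$ and these payoffs. After the action profile $x$, the component $z'$ has density $q(\cdot|z,x)$, the vector $y'$ has the law $P(\cdot|x,z')$ of $\theta(x,z')+(\zeta_{i,n})_{i,n}$, and $\zeta_*'$ is independent.

Let $p$ be the density of $\zeta_{i,n}$. Then
$$\int\big(\sqrt{p(t-a)}-\sqrt{p(t)}\big)^2dt\le a^2\int\big((\sqrt p)'\big)^2dt=\frac{\pi^2a^2}4.$$
The squared Hellinger distance is subadditive over products, and the Hellinger distance bounds the total variation distance up to a constant. Hence, as in \cite{Shepp},
$$\|P(\cdot|x,z')-P(\cdot|\tilde x,z')\|_{TV}\le C_3\|\theta(x,z')-\theta(\tilde x,z')\|_{\ell_2}.$$
By dominated convergence and the assumption on $q$, the law of $(z',y')$ is norm continuous in $x$. If $(x^l)$ is a dense sequence in $K$, the same bound shows that this law is absolutely continuous with respect to $\lambda(dz')\sum_{l\ge1}2^{-l}P(dy'|x^l,z')$.

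The cited theorem now gives an equilibrium that depends on $(z,y,\zeta_*)$. This triple is a function of the current state of the original game. It determines the feasible actions, the stage payoffs and, together with $x$, the law of its own next value. The equilibrium equations of the two games are therefore the same, and the strategy profile is an equilibrium of the original game. \qed

\subsection{Proof of Proposition~\ref{prop-grid}}

Define $\Lambda^N_z$ as in the proof of Theorem~\ref{thm-main}, with $A^N(z)$ in place of $A(z)$. Include all these operators in the supremum that defines $\omega_z$. Since Lemma~\ref{lem-key} is uniform over menus, we still have $\omega_z(\tau)\to0$.

Let $V^N(z)(k)\in\cC$ be the stream of expected stage payoffs under $f^N$. The continuation stream, restricted to the finite set $A^N(z)$, extends to an element of $\cW$. As the best reply is almost surely unique, $V^N(z)$ is the image of this element under $\Lambda_z^N$. So $V^N\in\cV$ and $V^N(z)=\Lambda_z^N(w_z^{V^N})$.

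By \eqref{eq-conv}, along a subsequence $w_z^{V^N}$ converges to some $w_z\in\cW$ for every $z$. Since $A^N(z)\to A(z)$, the best replies converge to $f(k,z,r)=x_{w_z}(k,z,r)$ whenever this maximizer is unique, and hence for almost every $r$. Therefore $V^N(z)\to V(z):=\Lambda_z(w_z)$ for every $z$. Dominated convergence gives $w_z=w_z^V$. Thus $V$ is a fixed point of $\Phi$, and $f$ is an equilibrium. \qed

\subsection{Proof of Proposition~\ref{prop-counter}}

In both games $Z=\{0,1,2,3\}$, all discount factors are $1/2$, and unspecified payoffs are $0$. At $z=i\in\{1,2\}$, player $i$ chooses $x\in[-1,1]$ and receives $-x^2$. The game then moves to $z=3$, where $k$ denotes this choice, and from there to the absorbing state $z=0$. All averages below are also taken over the sunspot, if there is one.

(1) At $z=3$, player~3 chooses $x\in[-1,1]$, and players 1, 2 and 3 receive $x$, $-x$ and $kx$. In an equilibrium, let $p(k)$ be the mean of player~3's action. Then $p(k)=1$ for $k>0$ and $p(k)=-1$ for $k<0$. At $z=1$, the function $-x^2+p(x)/2$ has a maximizer only if $p(0)=1$. At $z=2$, the function $-x^2-p(x)/2$ has a maximizer only if $p(0)=-1$. This is a contradiction.

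(2) There are four players. Add $r_ix_i$ to each player's payoff, with $r_i$ uniform on $[-1/10,1/10]$. An inactive player has the single action $0$. At $z=3$, players 3 and 4 simultaneously choose $x_3\in\{-1,0,1\}$ and $x_4\in\{-1,1\}$, and
$$u_1=-u_2=1-x_3^2,\qquad u_3=x_3x_4+\tfrac k2(1-x_3^2)+r_3x_3,\qquad u_4=-x_3x_4+r_4x_4.$$

In every equilibrium of this stage, $\bE x_3=r_4$. Indeed, if $\bE x_3>r_4$, then player~4 chooses $-1$. Player~3's unique best reply is then $-1$, which contradicts $\bE x_3>r_4$. The case $\bE x_3<r_4$ is symmetric.

Player~3's payoffs from the actions $1$ and $-1$ sum to zero, and the action $0$ yields $k/2$. If $k<0$, she never uses $0$. If $k>0$, she uses at most one of $1$ and $-1$, so she plays $0$ with probability $1-|r_4|$. Let $p(k)$ be the probability that $x_3=0$, averaged over the shocks. Then $p(k)=0$ for $k<0$ and $p(k)=19/20$ for $k>0$.

At $z=1$ with $r_1<0$, player~1 maximizes $-x^2+r_1x+p(x)/2$. Over $x\ne0$ the supremum is $19/40$ and is not attained. So a best reply exists only if $p(0)\ge19/20$. At $z=2$ with $r_2>0$, player~2 maximizes $-x^2+r_2x-p(x)/2$. Over $x\ne0$ the supremum is $0$ and is not attained. So a best reply exists only if $p(0)=0$. This is a contradiction. \qed

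\end{document}
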